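\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newcommand{\heading}[2]{\vspace{5mm}\begin{center}#1 {\it #2}\end{center}\vspace{2mm}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\baselineskip=17pt

\begin{center}
{\bf Elements of high order in finite fields of every degree}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}

\begin{center}
{\it Abstract}
\end{center}

For each fixed prime $p$, we give a deterministic polynomial-time algorithm
which finds, for every $n$, an element of $\bbF_{p^{n}}$ of multiplicative
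order at least $\exp(n^{1/9-o(1)})$.

\begin{center}
\rule{5.0cm}{0.3mm}
\end{center}

\heading{1.}{Introduction}

This article concerns the problem of constructing, in polynomial time, an
element of provably high order in a finite field whose degree is prescribed.

We first make these terms precise. Fix a prime $p$. The {\it order} of a
non-zero element of $\bbF_{p^{n}}$ is its order in the multiplicative group,
and {\it polynomial time} means a number of bit operations polynomial in $n$.
An element of order $p^{n}-1$ is a {\it primitive root}. A {\it primitive
divisor} of $p^{n}-1$ is a prime factor which divides no $p^{d}-1$ with
$0<d<n$.

Shoup \cite{Sh2} and Shparlinski \cite{Shp} showed how to write down, in
polynomial time, a list of elements of $\bbF_{p^{n}}$ containing a primitive
root. No efficient way is known of recognising that element without the
factorization of $p^{n}-1$. By testing the members of the list one obtains an
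element whose order exceeds any fixed power of $n$, and the problem is to do
substantially better.

This has been done for special degrees. Von zur Gathen and Shparlinski
\cite{GS} proved that certain Gauss periods have order at least
$\exp(c\sqrt{n})$, with $c>0$, when $2n+1$ is a prime having $p$ as a
primitive root; see also \cite{ASV}. Cheng \cite{Che} reached
$\exp(cn/\log n)$ for a degree $n$ which the algorithm itself selects from a
given range. Other special degrees were treated by Voloch \cite{Vol} and by
Cheng, Gao and Wan \cite{CGW}.

For a prescribed degree, the closest earlier work is that of Gao \cite{Gao},
later refined by Popovych \cite{Pop}. It gives the order
$\exp(c\log^{2}n/\log\log n)$, but depends on a conjecture about the
irreducible factors of polynomials $X^{p^{k}}-g(X)$ with $g$ of small degree.
As far as we know, no polynomial-time algorithm has been proved to give even
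superpolynomial order for all large $n$.

We obtain, with no hypothesis, an order which is exponential in a power of $n$.

\begin{theorem}
\label{thm:main}
Let $p$ be a prime. There is a deterministic algorithm which, given $n$,
produces in polynomial time an irreducible polynomial of degree $n$ over
$\bbF_{p}$. For each $\eps>0$ and all $n>n_{0}(p,\eps)$, the roots of this
polynomial have order at least $\exp(n^{1/9-\eps})$.
\end{theorem}

Berlekamp's algorithm \cite{Ber} then locates such a root in any given model
of $\bbF_{p^{n}}$.

Following Couveignes and Lercier \cite{CL1,CL2}, we realise a finite field by
a point of an algebraic group on which Frobenius acts as a translation. A
suitable group will be found only over an extension $\bbF_{Q}$ of $\bbF_{p}$.
We must therefore return to the desired field by a norm, and a norm could
destroy the order. The main step is to show that it does not.

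Let $Q=p^{m}$, and let $\pi$ be the $Q$-th power Frobenius. Let $C$ be a
smooth projective curve of genus two over $\bbF_{Q}$, with Jacobian $A$ and
hyperelliptic map $x:C\to\bbP^{1}$. Write $D_{\infty}=\infty_{1}+\infty_{2}$
for the polar divisor of $x$. Each non-zero point of $A$ is the class
$[P_{1}+P_{2}-D_{\infty}]$ for a unique unordered pair $P_{1},P_{2}$.

\begin{theorem}
\label{thm:norm}
Suppose that $A$ is simple over $\bbF_{Q}$, and that $T\in A(\bbF_{Q})$ has
order $r$ prime to $m$. Let $P=[P_{1}+P_{2}-D_{\infty}]$ be a geometric point
of $A$ with $\pi P=P+T$, and let $x_{0}\in\bbF_{Q}$ be a value not taken by
$x$ on $C(\bbF_{Q})$. If $w\geq m$ is an integer with
\begin{equation}
\label{eq:hyp}
r>24^{3}p^{4}m^{2}w^{3}Q,
\end{equation}
then $x(P_{1}),x(P_{2})\notin\{x_{0},\infty\}$, and
\[
\xi=\bigl((x(P_{1})-x_{0})(x(P_{2})-x_{0})\bigr)^{(Q^{r}-1)/(p^{r}-1)}
\]
is an element of $\bbF_{p^{r}}$ of order at least $p^{w}$.
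\end{theorem}

If $\xi$ had small order, a product of few functions on $A$, raised to large
powers, would equal $1$ at many points. We rule this out in Section~2 with an
auxiliary function and a zero estimate, as one would for a linear form in
logarithms. The auxiliary function is that of Stepanov's method \cite{Ste},
in a form close to those of Heath-Brown and Konyagin \cite{HK} and of Corvaja
and Zannier \cite{CZ}. Section~3 supplies the curve, and Section~4 describes
the algorithm.

The use of a surface is essential to our argument. On an elliptic curve it
would need $r$ somewhat larger than $Q^{1/2}$, while the Hasse interval
guarantees a multiple of $r$ only for $r$ up to about $Q^{1/2}$. On a surface
the two thresholds are $Q$ and $Q^{3/2}$.

We do not construct a primitive root, and we do not treat large
characteristic. The algorithm is not meant to be practical, and we have no
reason to think that the exponent $1/9$ is best possible.

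\heading{2.}{The Order of a Norm}

Throughout this section the hypotheses of Theorem~\ref{thm:norm} are in force.
Points, functions and divisors are taken over an algebraic closure $K$ of
$\bbF_{Q}$. Let $Z$ be the group generated by $T$. Since $\pi^{i}P=P+iT$, the
point $P$ is defined over $\bbF_{Q^{r}}$ and its orbit under $\pi$ is $P+Z$.

For $R\in C(K)$, put
\[
\Theta_{R}=\{[R+R'-D_{\infty}]:R'\in C\}.
\]
These smooth curves are translates of the theta divisor, and
$\Theta_{R}+t=\Theta_{R'}$ holds only for $t=[R'-R]$. Their common numerical
class $\Theta$ is ample, is invariant under Galois conjugation, and has
$\Theta^{2}=2$. For a divisor $D$, let $\calL(D)$ consist of $0$ and the
functions $G$ with $\dv G+D\geq0$. If $D$ is numerically equivalent to
$k\Theta$ with $k\geq1$, the Riemann--Roch theorem gives
\begin{equation}
\label{eq:rr}
\dim_{K}\calL(D)=k^{2}.
\end{equation}

We begin with the zero estimate. The way in which its proof uses the Hodge
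index theorem is familiar from the study of Seshadri constants; compare
\cite{EL}.

\begin{lemma}
\label{lem:zero}
For every effective divisor $Y$ on $A$ and every $t\in A(K)$,
\[
\sum_{z\in t+Z}\mult_{z}Y\leq\sqrt{r}\,(Y\cdot\Theta).
\]
\end{lemma}

\begin{proof}
Call the sum $\mu$. By additivity and translation we may take $Y$ to be an
irreducible curve through the origin, and $t=0$. As $A$ contains no rational
curve, the adjunction formula shows that $Y^{2}\geq0$, with equality only if
$Y$ is an elliptic subgroup.

Suppose that $Y^{2}>0$. The isogeny $\phi:A\to A/Z$ is \'etale of degree $r$.
Put $Y'=\phi(Y)$, and let $r_{0}$ be the order of the stabiliser of $Y$ in
$Z$. Then $\phi^{*}Y'$ is the sum of the $r/r_{0}$ distinct translates of $Y$
by elements of $Z$. Hence
\[
\mu':=\mult_{0}Y'=\mu/r_{0},\qquad (Y')^{2}=rY^{2}/r_{0}^{2}>0.
\]
The geometric genus of $Y'$ is at least one, so adjunction gives
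$(Y')^{2}\geq\mu'(\mu'-1)$. Thus $(\mu')^{2}\leq2(Y')^{2}$, and by the Hodge
index theorem
\[
\mu^{2}\leq2rY^{2}\leq r(Y\cdot\Theta)^{2}.
\]

Now suppose that $Y$ is an elliptic subgroup, so that $\mu=|Y\cap Z|\leq r$.
Because $A$ is simple over $\bbF_{Q}$, the Frobenius conjugate $Y^{\pi}$
differs from $Y$. It contains $Y\cap Z$. Using the Hodge index theorem again,
\[
\mu\leq Y\cdot Y^{\pi}=\tfrac12(Y+Y^{\pi})^{2}\leq(Y\cdot\Theta)^{2}.
\]
The product of the two bounds for $\mu$ gives the result.
\end{proof}

Next we need derivatives. Let $u_{1},u_{2}$ be local parameters at the origin
of $A$. Expanding $G(t+u)$ about $u=0$ defines a homomorphism of $K$-algebras
\[
K(A)\to K(A)[[u_{1},u_{2}]],\qquad
G\mapsto\sum_{\kappa}(D^{\kappa}G)\,u_{1}^{\kappa_{1}}u_{2}^{\kappa_{2}}.
\]
Write $|\kappa|=\kappa_{1}+\kappa_{2}$. If $G$ is regular at a point, then so
is each $D^{\kappa}G$, and $G$ vanishes there to order at least $\lambda$
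exactly when all the $D^{\kappa}G$ with $|\kappa|<\lambda$ vanish there.

\begin{lemma}
\label{lem:deriv}
For every prime divisor $Y$ and every non-zero function $G$,
\[
\ord_{Y}D^{\kappa}G\geq\ord_{Y}G-|\kappa|.
\]
\end{lemma}

\begin{proof}
In the local ring of $Y$, write $G=\gamma^{e}G_{0}$ with $\gamma$ a
uniformiser and $G_{0}$ a unit. The expansion of $G$ is the product of that of
$G_{0}$ with
\[
\gamma^{e}\Bigl(1+\gamma^{-1}\sum_{\kappa\neq0}(D^{\kappa}\gamma)
u_{1}^{\kappa_{1}}u_{2}^{\kappa_{2}}\Bigr)^{e}.
\]
When the bracket is expanded, a term of total degree $j$ in $u_{1},u_{2}$
involves at most $j$ factors $\gamma^{-1}$.
\end{proof}

Let $f\in\bbF_{Q}(A)$ be the function given by
\[
f([R_{1}+R_{2}-D_{\infty}])=(x(R_{1})-x_{0})(x(R_{2})-x_{0}).
\]
The fibre of $x$ over $x_{0}$ consists of two distinct points $R$ and $\pi R$,
and
\[
\dv f=\Theta_{R}+\Theta_{\pi R}-\Theta_{\infty_{1}}-\Theta_{\infty_{2}}.
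\]
We put $\Gamma=\Theta_{R}$.

\begin{lemma}
\label{lem:f}
{\rm (i)} The support of $\dv f$ does not meet $P+Z$.

\noindent
{\rm (ii)} If $z\in Z$ is non-zero, then $\Gamma+z$ is not a component of
$\dv f$.
\end{lemma}

\begin{proof}
(i) The support is stable under $\pi$, so if it met $P+Z$ it would contain all
of it. Lemma~\ref{lem:zero} would then give $r\leq8\sqrt{r}$, contrary to
(\ref{eq:hyp}).

(ii) Otherwise $[R'-R]$ is fixed by $\pi$ for some
$R'\in\{\pi R,\infty_{1},\infty_{2}\}$. The divisors $R'+\pi R$ and
$\pi R'+R$ are then linearly equivalent. They are distinct, since $R$ occurs
only in the second. On a curve of genus two this makes both of them fibres of
$x$, so $R'=R$, which is false.
\end{proof}

Part (i) shows that $x(P_{1}),x(P_{2})\notin\{x_{0},\infty\}$, and that $\xi$
is the norm of $f(P)\neq0$ from $\bbF_{Q^{r}}$ to $\bbF_{p^{r}}$.

\heading{2.1.}{Proof of Theorem~{\rm\ref{thm:norm}}}

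Assume that the order of $\xi$ is less than $p^{w}$. Multiplying it by a power
of $p$, we find an integer
\[
N=\sum_{i=0}^{w-1}d_{i}p^{i},\qquad 0\leq d_{i}<p,\quad d_{w-1}\geq1,
\]
with $\xi^{N}=1$. We translate this relation into a statement about functions
on $A$.

As $m$ and $r$ are coprime, the $p$-th power map on $\bbF_{Q^{r}}$ factors as
$\sigma\tau$, where $\sigma$ generates the Galois group over $\bbF_{Q}$ and
$\tau$ generates the Galois group over $\bbF_{p^{r}}$. We have $\sigma P=P+U$
for a generator $U$ of $Z$. For $i\in\bbZ$ put $f_{i}(t)=f(t+iU)$, so that
$\sigma^{i}(f(P))=f_{i}(P)$. Then $\tau^{j}(f(P))=f_{-j}(P)^{p^{j}}$, and
therefore
\[
\xi^{p^{i}}=\sigma^{i}(\xi)=\prod_{j=0}^{m-1}f_{i-j}(P)^{p^{j}}.
\]
It follows that the function
\[
H=\prod_{i=0}^{w-1}\prod_{j=0}^{m-1}f_{i-j}^{\,d_{i}p^{j}}
\]
takes the value $\xi^{N}=1$ at $P$. It is defined over $\bbF_{Q}$, so it
equals $1$ on all of $P+Z$, and so do its translates by elements of $Z$.

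The exponents in $H$ have sum at most $wQ$. Its polar divisor thus satisfies
\begin{equation}
\label{eq:poles}
(H)_{\infty}\cdot\Theta\leq4wQ.
\end{equation}

For $0\leq j<m$, the total exponent of $f_{w-1-j}$ in $H$ is
\[
e_{j}=d_{w-1}p^{j}+d_{w-2}p^{j-1}+\cdots+d_{w-1-j}.
\]
In particular,
\begin{equation}
\label{eq:growth}
e_{0}\geq1,\qquad e_{j+1}\geq pe_{j}\quad(0\leq j<m-1).
\end{equation}

Put $H_{j}(t)=H(t-(w-1-j)U)$. This is a product of powers of the $f_{i}$ with
$-2w<i<w$, in which $f_{0}$ has exponent $e_{j}$. Since $r>2w$,
Lemma~\ref{lem:f}(ii) gives
\begin{equation}
\label{eq:ord}
\ord_{\Gamma}H_{j}=e_{j}.
\end{equation}

\heading{2.1.1.}{A valuation of rank two}

Let $S_{0}$ be the sum of the distinct components of the divisors
$\dv f_{i}$ for $-2w<i<w$. There are at most $12w$ of them, and two distinct
ones meet in at most two points. So the set $E$ of points of $\Gamma$ lying on
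another component of $S_{0}$ has at most $24w$ elements.

By Lemma~\ref{lem:zero}, a given point lies on $\Gamma+v$ for at most
$2\sqrt{r}$ elements $v\in Z$. From (\ref{eq:hyp}) we have
$r>48w\sqrt{r}+12w$. Hence there is a $v\in Z$ such that $\Gamma+v$ avoids $E$
and is not a component of $S_{0}$. Put $H_{j}'(t)=H_{j}(t+v)$, and let
$S_{0}'$ be the translate of $S_{0}$ by $-v$.

As $\Theta^{2}>0$, we may choose a point $z\in\Gamma\cap(\Gamma-v)$. Let
$\iota\geq1$ be the intersection multiplicity of the two curves there. By the
choice of $v$, the curve $\Gamma$ is not a component of $S_{0}'$, and
$\Gamma-v$ is the only component of $S_{0}'$ through $z$.

Let $\gamma$ be a local equation for $\Gamma$ at $z$. For a non-zero function
$G$, define
\[
\nu(G)=\Bigl(\ord_{\Gamma}G,\
\ord_{z}\bigl((G\gamma^{-\ord_{\Gamma}G})|_{\Gamma}\bigr)\Bigr).
\]
This is a valuation with values in $\bbZ^{2}$, ordered lexicographically. By
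(\ref{eq:ord}), the first coordinate of $\nu(H_{j})$ is $e_{j}$, while
$\nu(H_{j}')=(0,\iota e_{j})$.

We now fix the parameters. Since $r\leq|A(\bbF_{Q})|\leq16Q^{2}$, condition
(\ref{eq:hyp}) implies $Q/(24w)>36p^{4}$. Let $L=p^{k}$ be the largest power
of $p$ with $L^{2}<Q/(24w)$, and put $\lambda=\lfloor L/2\rfloor$. Then
$L\geq4$, $k\leq m$ and
\begin{equation}
\label{eq:lambda}
\lambda^{2}\geq\frac{L^{2}}{9}\geq\frac{Q}{216p^{2}w}.
\end{equation}
The divisor $S=S_{0}+S_{0}'$ avoids $P+Z$, by Lemma~\ref{lem:f}(i). It is
numerically equivalent to $W\Theta$ for an integer $W\leq24w$, and so
\begin{equation}
\label{eq:sep}
2\lambda W\leq24wL<Q/L.
\end{equation}

Let $\ba=(a_{j})$ and $\bb=(b_{j})$ run over the vectors indexed by
$m-k\leq j<m$ with entries in $\{0,\ldots,p-1\}$. We consider the $L^{2}$
functions
\[
M_{\ba,\bb}=\prod_{j=m-k}^{m-1}H_{j}^{a_{j}}(H_{j}')^{b_{j}}.
\]
They equal $1$ on $P+Z$, and their divisors are supported on $S$.

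\begin{lemma}
\label{lem:indep}
If the functions $G_{\ba,\bb}\in\calL(\lambda S)$ are not all zero, then
\[
\Psi=\sum_{\ba,\bb}G_{\ba,\bb}M_{\ba,\bb}
\]
is not zero.
\end{lemma}

\begin{proof}
For non-zero $G\in\calL(\lambda S)$, write $\dv G+\lambda S=e\Gamma+Y$, where
$Y$ is effective and does not contain $\Gamma$. Then
$2e+Y\cdot\Gamma=2\lambda W$. So $e$ and the intersection multiplicity $e'$ of
$Y$ and $\Gamma$ at $z$ both lie between $0$ and $2\lambda W$. The vector
$\nu(G)-(e,e')$ does not depend on $G$. Thus the valuations of two non-zero
elements of $\calL(\lambda S)$ differ by at most $2\lambda W$ in each
coordinate.

Suppose that $\ba\neq\ba'$, and let $J$ be the largest index at which they
differ. By (\ref{eq:growth}),
\[
\Bigl|\sum_{j}(a_{j}-a_{j}')e_{j}\Bigr|
\geq e_{J}-\sum_{j=m-k}^{J-1}(p-1)e_{j}\geq e_{m-k}\geq Q/L.
\]
Hence the first coordinates of $\nu(M_{\ba,\bb})$ and $\nu(M_{\ba',\bb'})$
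differ by at least $Q/L$. If $\ba=\ba'$ and $\bb\neq\bb'$, the same estimate
applies to the second coordinates. By (\ref{eq:sep}), the non-zero terms of
$\Psi$ have distinct valuations, and so their sum is not zero.
\end{proof}

\heading{2.1.2.}{The auxiliary function}

Let $G\in\calL(\lambda S)$, let $M$ be one of the $M_{\ba,\bb}$, and let
$|\kappa|<\lambda$. The function $D^{\kappa}(GM)/M$ is regular outside $S$,
and by Lemma~\ref{lem:deriv} it lies in $\calL(2\lambda S)$. Note that the
size of the exponents in $M$ plays no part here.

We ask that the identities
\begin{equation}
\label{eq:system}
\sum_{\ba,\bb}\frac{D^{\kappa}(G_{\ba,\bb}M_{\ba,\bb})}{M_{\ba,\bb}}=0
\qquad(|\kappa|<\lambda)
\end{equation}
hold in $K(A)$. By (\ref{eq:rr}), this is a system of
$2\lambda(\lambda+1)\lambda^{2}W^{2}$ homogeneous linear equations over $K$
in $L^{2}\lambda^{2}W^{2}$ unknowns. Since
$2\lambda(\lambda+1)\leq L(L/2+1)<L^{2}$, it has a non-trivial solution. By
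Lemma~\ref{lem:indep}, the corresponding function $\Psi$ is not zero.

At a point of $P+Z$, all the functions involved are regular and every
$M_{\ba,\bb}$ equals $1$. So $D^{\kappa}\Psi$ takes the same value there as
the left-hand side of (\ref{eq:system}). Thus $\Psi$ vanishes to order at
least $\lambda$ at each point of $P+Z$.

The polar divisor of $\Psi$ is at most
\[
\lambda S+(p-1)\sum_{j=m-k}^{m-1}\bigl((H_{j})_{\infty}+(H_{j}')_{\infty}\bigr).
\]
By (\ref{eq:poles}) and (\ref{eq:sep}), its intersection number with $\Theta$
is at most
\[
2\lambda W+8(p-1)kwQ\leq8pmwQ.
\]
The same bound holds for the divisor of zeros. Lemma~\ref{lem:zero} now gives
$\lambda r\leq8pmwQ\sqrt{r}$, and with (\ref{eq:lambda}) we reach
\[
r\leq\frac{64p^{2}m^{2}w^{2}Q^{2}}{\lambda^{2}}\leq24^{3}p^{4}m^{2}w^{3}Q.
\]
This is incompatible with (\ref{eq:hyp}), and Theorem~\ref{thm:norm} is proved.

\heading{3.}{Preparations for the Proof of Theorem~{\rm\ref{thm:main}}}

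We have to show that a curve exists to which Theorem~\ref{thm:norm} can be
applied, with $r$ a large divisor of $n$. We first choose $Q$ and the
characteristic polynomial of Frobenius.

\begin{lemma}
\label{lem:weil}
Let $0<\eps<1/10$, and let $n$ be sufficiently large in terms of $p$ and
$\eps$. There are a prime $m$, with $Q=p^{m}\leq n^{2/3+\eps}$, and integers
$a,c$ with the following properties.

\noindent
{\rm (i)} $1\leq a\leq\sqrt{Q}/4$, $\ Q/10\leq c\leq5Q/2$ and $p\nmid c$.

\noindent
{\rm (ii)} The polynomial $g(X)=X^{2}+aX-c$ is irreducible over $\bbQ$, and
$n$ divides $g(Q+1)$.

\noindent
{\rm (iii)} The largest divisor of $n/\gcd(n,(Q-1)^{4})$ prime to $m$ is at
least $n^{1-\eps}$.
\end{lemma}

\begin{proof}
By the prime number theorem, there is a set of more than $1+4/\eps$ primes
$m$, any two differing by at least $10$, with
\[
n^{2/3+\eps/2}\leq p^{m}\leq n^{2/3+\eps}.
\]
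We shall discard a few of them.

Let $u_{m}$ be the product of $\gcd(n,(p^{m}-1)^{4}/(p-1)^{4})$ and the
largest power of $m$ dividing $n$. The numbers $(p^{m}-1)/(p-1)$ are
pairwise coprime, so $\prod_{m}u_{m}\leq n^{2}$. We discard the primes with
$u_{m}>n^{\eps/2}$, of which there are at most $4/\eps$. For the others, the
divisor in (iii) is at least $n/(p^{4}u_{m})\geq n^{1-\eps}$.

Put $B=n^{\eps/4}$. Call $m$ {\it special} if there is an integer $t$ with
\begin{equation}
\label{eq:t}
\sqrt{Q}/10\leq|t|\leq2\sqrt{Q}
\end{equation}
and $\gcd(n,Q+1-t)\geq Q/B$, where $Q=p^{m}$. Suppose that $m<m'$ are both
special, with integers $t$ and $t'$, and put $y=p^{m'-m}\geq2^{10}$. Consider
\[
\Delta=(yQ+1-t')-y(Q+1-t)=y(t-1)+1-t'.
\]
Since $|t'|\leq2\sqrt{yQ}\leq y\sqrt{Q}/16$, we have
$0<|\Delta|\leq3y\sqrt{Q}$ for large $n$. On the other hand, the two greatest
common divisors attached to $m$ and $m'$ both divide $n$. They therefore have
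a common factor of size at least
\[
\frac{yQ^{2}}{B^{2}n}\geq n^{\eps/4}y\sqrt{Q},
\]
and this factor divides $\Delta$. The contradiction shows that at most one of
our primes is special. We discard it, and fix one of the remaining primes $m$.

Put $J=Q^{3/2}/n\geq n^{3\eps/4}$. At least $J/6$ multiples $N$ of $n$ satisfy
\[
0\leq N-(Q+1)^{2}\leq Q^{3/2}/5.
\]
For each of them, the interval $[Q/10,5Q/2]$ contains two consecutive members
of the class $-N$ modulo $Q+1$. One of these is prime to $p$; call it $c$.
With $a=(N+c)/(Q+1)-(Q+1)$, property (i) holds and $g(Q+1)=N$.

It remains to bound the number of $N$ for which $g$ is reducible. By (i),
\begin{equation}
\label{eq:signs}
g(\pm\sqrt{Q}/10)<0<g(\pm2\sqrt{Q}),
\end{equation}
so the roots $t_{1},t_{2}$ of $g$ are real and satisfy (\ref{eq:t}). If they
are integers, then $N=(Q+1-t_{1})(Q+1-t_{2})$. After renumbering, we can write
$n=n_{1}n_{2}$ with $n_{1}\leq n_{2}$ and $n_{i}\mid Q+1-t_{i}$.

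Fix such a factorization of $n$. As $n_{2}\geq\sqrt{n}>4\sqrt{Q}$, there is at
most one choice for $t_{2}$. As $m$ is not special, $n_{2}<Q/B$, so there are
at most $4\sqrt{Q}/n_{1}+1\leq5J/B$ choices for $t_{1}$. Since $n$ has
$n^{o(1)}$ divisors, fewer than $J/6$ values of $N$ give a reducible $g$.
\end{proof}

We need a point of large order, and not only a large group. For this we use
three known results.

\vspace{2mm}

\noindent
(A) Let $\chi=X^{4}+aX^{3}+bX^{2}+aQX+Q^{2}\in\bbZ[X]$ be irreducible, with
all its roots of modulus $\sqrt{Q}$, and with $p\nmid b$. By the Honda--Tate
theorem, $\chi$ is the characteristic polynomial of an isogeny class of
ordinary abelian surfaces over $\bbF_{Q}$. If $a^{2}-b\neq Q$, this class
contains a principally polarized surface (Howe \cite[Theorem~1.3]{Howe}).

\vspace{2mm}

\noindent
(B) By Deligne \cite{Del}, the surfaces $A$ in this class correspond to the
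lattices $\Lambda$ in $V=\bbQ[F]/(\chi(F))$ which are stable under $F$ and
$Q/F$. The Tate module at $\ell\neq p$ is $\Lambda\otimes\bbZ_{\ell}$, and the
\'etale Tate module at $p$ is the part of $\Lambda\otimes\bbZ_{p}$ on which
$F$ is invertible. Hence $A(\bbF_{Q})\cong\Lambda/(F-1)\Lambda$. By
\cite[Section~4]{Howe}, principal polarizations correspond to the alternating
forms $\psi$ on $V$ for which $\Lambda$ is self-dual, which satisfy
$\psi(Fy,Fy')=Q\psi(y,y')$, and which obey a positivity condition that does
not involve $\Lambda$.

\vspace{2mm}

\noindent
(C) A principally polarized abelian surface over $\bbF_{Q}$ is the Jacobian of
a curve of genus two over $\bbF_{Q}$, a product of two elliptic curves, or the
restriction of scalars of an elliptic curve over $\bbF_{Q^{2}}$ (Weil; see
\cite[Theorem~1.3]{HNR}).

\begin{lemma}
\label{lem:curve}
Let $Q$ and $g$ be as in Lemma~$\ref{lem:weil}$, and put $N=g(Q+1)$. There is
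a curve of genus two over $\bbF_{Q}$ whose Jacobian has irreducible
characteristic polynomial and has a rational point of order
$N/\gcd(N,(Q-1)^{4})$.
\end{lemma}

\begin{proof}
Put
\[
\chi(X)=X^{2}g(X+Q/X)=X^{4}+aX^{3}+(2Q-c)X^{2}+aQX+Q^{2},
\]
so that $\chi(1)=N$. By (\ref{eq:signs}), the roots of $\chi$ are non-real and
have modulus $\sqrt{Q}$. Each generates a field containing the real quadratic
field defined by $g$, so $\chi$ is irreducible. Also $p\nmid2Q-c$ and
$a^{2}-(2Q-c)<Q$. Thus (A) and (B) provide a polarizing form $\psi$ and a
self-dual lattice $\Lambda$. We shall alter $\Lambda$ at the primes dividing
$N$, keeping $\psi$ fixed.

Let $\ell$ be such a prime. Call a root $\omega\in\overline{\bbQ}_{\ell}$ of
$\chi$ {\it close} if $\ord_{\ell}(\omega-1)>\ord_{\ell}(Q-1)$. Write
$\chi=\chi^{+}\chi^{-}$ with monic factors in $\bbZ_{\ell}[X]$, the roots of
$\chi^{+}$ being the close ones. Then
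\begin{equation}
\label{eq:close}
\ord_{\ell}\chi^{+}(1)\geq\ord_{\ell}N-4\ord_{\ell}(Q-1).
\end{equation}
The product of two close roots, equal or not, cannot be $Q$. Since the roots
of $\chi$ are permuted by $\omega\mapsto Q/\omega$, we have
$\deg\chi^{+}\leq2$.

We claim that there is a self-dual lattice $\Lambda_{\ell}'$ in
$V_{\ell}=V\otimes\bbQ_{\ell}$, stable under $F$ and $Q/F$, such that
$\Lambda_{\ell}'/(F-1)\Lambda_{\ell}'$ maps onto
$\bbZ_{\ell}/\chi^{+}(1)\bbZ_{\ell}$. Let $V^{\pm}$ be the kernel of
$\chi^{\pm}(F)$ on $V_{\ell}$. If $\deg\chi^{+}\leq1$, then
$\Lambda\otimes\bbZ_{\ell}$ will do, as one sees from its image in
$V_{\ell}/V^{-}$.

If $\deg\chi^{+}=2$, the roots of $\chi^{-}$ are the numbers $Q/\omega$ with
$\omega$ close. So no two roots of the same factor have product $Q$. It
follows that $V^{+}$ and $V^{-}$ are isotropic, and $\psi$ puts them in
duality. Choose a lattice $\Lambda^{+}\subset V^{+}$ which is free of rank one
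over $\bbZ_{\ell}[F]/(\chi^{+}(F))$. Close roots are units, so $\Lambda^{+}$
is stable under $Q/F$ too. As $F$ and $Q/F$ are adjoint, the dual lattice
$\Lambda^{-}\subset V^{-}$ is also stable under both. Then
$\Lambda_{\ell}'=\Lambda^{+}\oplus\Lambda^{-}$ proves the claim.

Let $\Lambda'\subset V$ be the lattice whose completion is $\Lambda_{\ell}'$
at each $\ell\mid N$, and which agrees with $\Lambda$ at the other primes. By
(B) and (\ref{eq:close}), it corresponds to a principally polarized surface
with a rational point of the required order. This surface is simple, so it is
not a product. It is not a restriction of scalars either, since $a\neq0$. By
(C), it is a Jacobian.
\end{proof}

\heading{4.}{Proof of Theorem~{\rm\ref{thm:main}}}

In fixed characteristic, there are deterministic polynomial-time algorithms
for constructing a field of given degree \cite{Sh1}, and for finding the roots
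of a polynomial in it \cite{Ber}. We use these freely.

Every curve of genus two over $\bbF_{Q}$ is given by an equation
\begin{equation}
\label{eq:model}
y^{2}+g_{1}(x)y=g_{2}(x),\qquad\deg g_{1}\leq3,\quad\deg g_{2}\leq6,
\end{equation}
together with the chart with coordinates $1/x$ and $y/x^{3}$. The coefficients
giving a smooth curve of genus two form an open subset of an affine space over
$\bbF_{p}$. Over this set, the linear equivalence
\begin{equation}
\label{eq:add}
R_{1}+R_{2}+R_{3}+R_{4}\sim R_{5}+R_{6}+D_{\infty}
\end{equation}
is a closed condition on six points of the curve. Hence smoothness and
(\ref{eq:add}) are described, chart by chart, by finitely many polynomials
which do not depend on $n$ or $Q$. These polynomials are built into the
algorithm.

The first step is an exhaustive search. We run through all $m\geq1$ with
$Q=p^{m}\leq n$, and all smooth curves (\ref{eq:model}) over $\bbF_{Q}$.
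Counting points over $\bbF_{Q}$ and $\bbF_{Q^{2}}$ gives the characteristic
polynomial. We keep the curves for which it is irreducible; their Jacobians
are simple. The points of $A(\bbF_{Q})$ are represented by the rational
effective divisors of degree two. So we can list them, build the addition
table from (\ref{eq:add}), and find all their orders, in time $Q^{O(1)}$.

Among the triples $(m,C,T)$ in which the order $r$ of $T$ divides $n$ and is
prime to $m$, we select one with $r/Q$ as large as possible. If there is none,
or if (\ref{eq:hyp}) fails with $w=m$, the algorithm returns any irreducible
polynomial of degree $n$.

Let $0<\eps<1/10$. By Lemmas~\ref{lem:weil} and \ref{lem:curve}, the selected
triple has $r/Q\geq n^{1/3-2\eps}$ when $n$ is large. Put
$w=\lceil2n^{1/9-\eps}\rceil$. Since $m\leq\log n/\log2$, we have $w\geq m$
and
\[
24^{3}p^{4}m^{2}w^{3}<n^{1/3-2\eps}\leq r/Q
\]
for large $n$. So (\ref{eq:hyp}) holds for this $w$, and in particular the
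algorithm does not stop early.

The second step is to find $x_{0}$, which is done by trial. Such a value
exists. Otherwise, as $x$ has at most six branch points, we would have
\[
2(Q-6)\leq|C(\bbF_{Q})|\leq Q+1+4\sqrt{Q},
\]
whereas (\ref{eq:hyp}) and $r\leq16Q^{2}$ force $Q>864$.

The third step is to find $P$. Write $T=[T_{1}+T_{2}-D_{\infty}]$. We look for
affine points $P_{1},P_{2}$ of (\ref{eq:model}) with
\[
P_{1}+P_{2}+T_{1}+T_{2}\sim\pi P_{1}+\pi P_{2}+D_{\infty}.
\]
By (\ref{eq:add}), this is a system of boundedly many polynomial equations of
degree $O(Q)$ over $\bbF_{Q^{2}}$, in the four coordinates of $P_{1}$ and
$P_{2}$. The isogeny $\pi-1$ is surjective, with kernel $A(\bbF_{Q})$, and the
points above $T$ are non-zero. So the system has at most
$2|A(\bbF_{Q})|\leq32Q^{2}$ solutions. By Theorem~\ref{thm:norm}, it has at
least one. All solutions are defined over $\bbF_{Q^{2r}}$.

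For each of the four coordinates, some non-zero polynomial in that coordinate
alone, of degree at most $32Q^{2}$, vanishes on the solutions. By the effective
Nullstellensatz in a bounded number of variables \cite{Kol}, a power of this
polynomial is a combination of the equations with multipliers of degree
$Q^{O(1)}$. Linear algebra therefore finds, in time $Q^{O(1)}$, a non-zero
polynomial in each coordinate which lies in the ideal of the system. We compute
the roots of these four polynomials in $\bbF_{Q^{2r}}$ and test all the
resulting quadruples. This yields $P_{1}$ and $P_{2}$.

We now compute $\xi$ by repeated squaring. It lies in
$\bbF_{p^{r}}\subseteq\bbF_{p^{n}}$. By Theorem~\ref{thm:norm}, its order for
large $n$ is at least
\[
p^{w}\geq\exp(n^{1/9-\eps}).
\]
If $\xi$ has degree $n$ over $\bbF_{p}$, we return its minimal polynomial.

Otherwise one more step is needed. Let $N_{1}$ be the largest divisor of
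$p^{n}-1$ composed of primitive divisors. It can be computed by repeatedly
removing common factors with the numbers $p^{d}-1$, $0<d<n$. Since $n>6$,
Zsigmondy's theorem \cite{Zs} gives $N_{1}>1$. Take a list of non-zero elements
of $\bbF_{p^{n}}$ containing a primitive root, as constructed in \cite{Sh2},
and raise each member to the power $(p^{n}-1)/N_{1}$. One of the results,
$\eta$ say, is different from $1$.

The order of $\eta$ divides $N_{1}$. It is prime to the order of $\xi$, because
$\xi$ lies in a proper subfield. Hence the order of $\xi\eta$ is a multiple of
the order of $\xi$, and also of a primitive divisor of $p^{n}-1$. So $\xi\eta$
has degree $n$, and we return its minimal polynomial.

As $Q\leq n$ and $r\leq n$, every step takes polynomial time, and none of them
depends on $\eps$. This proves Theorem~\ref{thm:main}.

\end{document}
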